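\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Mn}{\mathbb{M}^{n{\times}n}}
\newcommand{\Mt}{\mathbb{M}^{3{\times}3}}
\newcommand{\Om}{\Omega}
\newcommand{\na}{\nabla}
\newcommand{\pa}{\partial}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\diag}{diag}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title[Incompatible elastic wells]{The two-well conjecture and attainment results for incompatible elastic wells}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study frame indifferent energy densities whose wells have no rank-one connections. For two wells we prove, in every dimension, that no microstructure can form, as conjectured by Kinderlehrer, and we obtain the corresponding geometric rigidity estimate. In the opposite direction, we use convex integration to find finitely many pairwise incompatible wells in dimension three for which there are non-affine deformations with zero energy and affine boundary values.
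\end{abstract}

\maketitle

\noindent Keywords: two-well problem, gradient Young measures, geometric rigidity, convex integration.

\noindent MSC 2020: 49J45, 74N15, 74B20, 74G65.

\section{Introduction}

A crystal which undergoes a solid-to-solid phase transformation can be free of stress in several ways. Each phase is described by an invertible matrix $A_i\in\Mn$ and, by frame indifference, the stored energy density $W\geq0$ vanishes on a union of wells
\begin{equation}\label{wells}
K=SO(n)A_1\cup\dots\cup SO(n)A_N.
\end{equation}
If two wells contain matrices whose difference has rank one, then the two phases can meet along a plane and form arbitrarily fine layers. We call two wells $SO(n)A$ and $SO(n)B$ \emph{incompatible} if
\begin{equation}\label{incomp}
\rank(RA-B)\geq2\qquad\mbox{for every }R\in SO(n).
\end{equation}
A basic question in the theory of Ball and James \cite{BJ87} is whether pairwise incompatible wells can form a microstructure all the same. In its approximate version, one asks for a sequence of equi-Lipschitz deformations $y_k:\Om\to\R^n$ such that
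\begin{equation}\label{approx}
\dist(\na y_k,K)\to0\quad\mbox{in measure},
\end{equation}
but no subsequence of $\{\na y_k\}$ converges in measure to a constant. Equivalently, one asks for a nontrivial gradient Young measure supported in $K$. In the exact version, one asks for a non-affine Lipschitz solution of
\begin{equation}\label{exact}
\na y\in K\quad\mbox{a.e.~in }\Om.
\end{equation}

There is no microstructure if $N=1$, by a theorem of Reshetnyak \cite{Re}. There is none if $n=2$ either, whatever the number of wells, by the work of \v Sver\'ak \cite{Sv1,Sv2} and of Bhattacharya, Firoozye, James, and Kohn \cite{BFJK}. The latter authors also show that for $n\geq3$ three pairwise incompatible wells can support a nontrivial gradient Young measure. The case which is left is $N=2$, $n\geq3$. Kinderlehrer conjectured that two incompatible wells never form a microstructure (see \cite{Ki} for the two-well problem, and \cite{DKMS,BJ15} for a discussion of the conjecture).

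The conjecture was proved by Matos \cite{Ma} and \v Sver\'ak \cite{Sv1} under additional inequalities on the singular values of $BA^{-1}$. The best result we know of is due to Dolzmann, Kirchheim, M\"uller, and \v Sver\'ak \cite{DKMS}, who proved it for $n=3$ when $BA^{-1}$ lies in a certain large neighbourhood of the identity. They also showed that the rank-one convex hull of two incompatible wells in $\Mt$ is always trivial, whereas the polyconvex hull need not be. Hence the minors relations alone cannot decide the question. On the quantitative side, Chaudhuri and M\"uller \cite{CM} extended the rigidity estimate of Friesecke, James, and M\"uller \cite{FJM} to two wells satisfying the condition of Matos, and De Lellis and Sz\'ekelyhidi \cite{DS} showed that such an estimate follows from the absence of microstructure.

In this paper we prove the conjecture in every dimension, with no restriction on the wells. Theorem \ref{main} states that if $K=SO(n)A\cup SO(n)B$ satisfies \eqref{incomp}, then every gradient Young measure supported in $K$ is a constant Dirac mass, and
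\[
\min_{X\in K}\int_\Om|\na y-X|^p\,dx\leq C\int_\Om\dist^p(\na y,K)\,dx,\qquad 1<p<\infty.
\]
We also treat the exact version of the question. Theorem \ref{attain} provides finitely many pairwise incompatible wells in $\Mt$, all with the same singular values, for which \eqref{exact} can be solved with $y(x)=Fx$ on $\pa\Om$, for every $F$ in a neighbourhood of the identity in $\{\det F=1\}$. Finite sets of matrices with no rank-one connections and with non-affine exact solutions were found by Kirchheim and Preiss (see \cite{Kir1,Kir2}), but these sets are not frame indifferent. Attainment for finitely many wells in dimension three was obtained by Conti, Dolzmann, and Kirchheim \cite{CDK} for the tetragonal wells, which are rank-one connected.

Our attainment result builds on the treatment of nematic elastomers by Agostiniani, Dal Maso, and DeSimone \cite{ADD}. There the zero set of the energy consists of all volume preserving matrices with given singular values. The gradients which can be generated from it are described by bounds on the extreme stretches, and minimizers are found by approaching the zero set from the side where these bounds are strict. Bounds on the stretches also appear in our rigidity result.

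For two wells, we observe that \eqref{incomp} is itself a bound on the stretches. After a change of variables, one well is $SO(n)$ and the other one strictly shortens all the vectors of a fixed two-dimensional plane. Theorem \ref{general} shows that a well which saturates such a bound cannot coexist with any compact set on which the bound is strict. No convex integration is involved in this part. We first prove, by combining one $2{\times}2$ minor with the estimate of \cite{FJM}, that the short phase disappears from the middle of any ball in which its volume fraction is small. We then prove that the resulting rigid region cannot have a boundary, because its plane sections are convex and there is too little room for the short phase near a chord. Segments of preserved length have been used before in multiwell problems with surface energy, see for instance \cite{CS}.

For many wells, we use the inner approximation of \cite{ADD} itself, and we show that its last stage can be steered towards finitely many orientations in general position.

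Section \ref{two} contains the results on two wells, and Section \ref{many} the attainment result. In Section \ref{app} we carry out a covering argument, adapted from \cite{BJ15,DS}, which completes the proof of Theorem \ref{general}.

\section{Two incompatible wells}\label{two}

In this section $n\geq2$ and $\Om$ is a bounded, connected, open subset of $\R^n$. Vectors and matrices carry the Euclidean norm. By a \emph{gradient Young measure} on $\Om$ we mean the Young measure $\nu=(\nu_x)_{x\in\Om}$ generated by the gradients of a sequence $\{y_k\}$ which converges weakly$^*$ in $W^{1,\infty}(\Om;\R^n)$. The limit $y$ is called the underlying deformation. By the weak continuity of minors (see, e.g., \cite{Mu}),
\begin{equation}\label{minors}
J(\na y(x))=\int J(X)\,d\nu_x(X)\qquad\mbox{for a.e. }x\in\Om,
\end{equation}
whenever $J(X)$ is an affine function of the minors of $X$. In particular, $\na y(x)$ is the barycentre of $\nu_x$.

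\begin{theorem}\label{main}
Let $A$, $B\in\Mn$ be invertible matrices satisfying \eqref{incomp}, and let $K:=SO(n)A\cup SO(n)B$.
\begin{itemize}
\item[(i)] If $\nu$ is a gradient Young measure on $\Om$ supported in $K$, then there exists $X\in K$ such that $\nu_x=\delta_X$ for a.e.~$x\in\Om$.
\item[(ii)] If $\Om$ is convex and $1<p<\infty$, then there exists $C=C(A,B,\Om,p)$ such that
\begin{equation}\label{rig}
\min_{X\in K}\int_\Om|\na y-X|^p\,dx\leq C\int_\Om\dist^p(\na y,K)\,dx
\end{equation}
for every $y\in W^{1,p}(\Om;\R^n)$.
\end{itemize}
\end{theorem}

\subsection{Reduction to a bound on the stretches}

We deduce Theorem \ref{main} from the following result, in which the second phase is not required to be a well.

\begin{theorem}\label{general}
Let $L\subset\Mn$ be a nonempty compact set. Suppose that there exist a two-dimensional subspace $\Pi\subseteq\R^n$ and $\eta\in(0,1)$ such that
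\begin{equation}\label{short}
|Xe|\leq(1-\eta)|e|\qquad\mbox{for every }X\in L\mbox{ and }e\in\Pi.
\end{equation}
Let $K:=SO(n)\cup L$, let $\Om$ be convex, and let $1\leq p<\infty$. Then there exists $C=C(L,\Om,p)$ such that, for every $y\in W^{1,p}(\Om;\R^n)$,
\begin{equation}\label{sep}
\min\left\{\int_\Om\dist^p(\na y,SO(n))\,dx,\int_\Om\dist^p(\na y,L)\,dx\right\}\leq C\int_\Om\dist^p(\na y,K)\,dx.
\end{equation}
\end{theorem}

We also need the rigidity estimate for one well. It is proved in \cite[Theorem 3.1]{FJM} for $p=2$; for the other exponents see \cite[Section 2.4]{CS} and \cite{CDM}.

\begin{theorem}\label{fjm}
Let $\omega\subset\R^n$ be a bounded, connected, open set with Lipschitz boundary, and let $1<p<\infty$. There exists $C=C(\omega,p)$ such that, for every $y\in W^{1,p}(\omega;\R^n)$,
\[
\min_{R\in SO(n)}\int_\omega|\na y-R|^p\,dx\leq C\int_\omega\dist^p(\na y,SO(n))\,dx.
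\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{main}]
We claim that the quadratic form $q(e):=|Ae|^2-|Be|^2$ is definite on some two-dimensional subspace. If not, $q$ has at most one positive and at most one negative eigenvalue, counted with multiplicity. Then $q(e)=(a\cdot e)^2-(b\cdot e)^2$ for some $a$, $b\in\R^n$, so that $q$ vanishes on a hyperplane $P$. The map $Ae\mapsto Be$, $e\in P$, is a linear isometry between two hyperplanes, and it extends to some $R\in SO(n)$. Thus $RA-B$ vanishes on $P$, which contradicts \eqref{incomp}.

Exchanging $A$ and $B$ if necessary, we may suppose that $q$ is positive definite on a two-dimensional subspace $\Pi_0$. Then $L:=SO(n)BA^{-1}$ satisfies \eqref{short} with $\Pi:=A\Pi_0$. Let $\Om$ be convex. We apply Theorem \ref{general} to $y\circ A^{-1}$ on $A\Om$. Since right multiplication by $A^{-1}$ is bi-Lipschitz on $\Mn$, we obtain
\[
\int_\Om\dist^p(\na y,SO(n)D)\,dx\leq C\int_\Om\dist^p(\na y,K)\,dx
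\]
for $D=A$ or for $D=B$. Theorem \ref{fjm}, applied to $y\circ D^{-1}$ on $D\Om$, now gives (ii).

To prove (i), let $\{\na y_k\}$ generate $\nu$, so that $\dist(\na y_k,K)\to0$ in $L^2(\Om)$. By (ii), on every ball contained in $\Om$ a subsequence of $\{\na y_k\}$ converges in $L^2$ to a constant matrix of $K$. Hence $\nu$ is a constant Dirac mass on every such ball, and (i) follows because $\Om$ is connected.
\end{proof}

\begin{remark}
If $y(x)=Fx$ on the boundary of a ball, then the average of $\na y$ on that ball is $F$. So \eqref{rig} and Jensen's inequality show that the quasiconvex envelope of $\dist^p(\cdot,K)$ is bounded below by $C^{-1}\dist^p(\cdot,K)$. In particular, $K$ coincides with its quasiconvex hull, also in the cases of \cite{DKMS} where its polyconvex hull is larger. We also note that, once (i) is known, the result of \cite{DS} extends \eqref{rig} to all bounded Lipschitz domains.
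\end{remark}

The main step towards Theorem \ref{general} is the following proposition, which excludes small positive volume fractions of $L$. The passage from it to Theorem \ref{general} is given in Section \ref{app}.

\begin{prop}\label{gap}
Let $L$ be a compact set satisfying \eqref{short}. There exists $\theta=\theta(L,\Om)\in(0,1)$ with the following property. If $\nu$ is a gradient Young measure on $\Om$ supported in $SO(n)\cup L$ and
\[
\int_\Om\nu_x(L)\,dx\leq\theta|\Om|,
\]
then there exists $R\in SO(n)$ such that $\nu_x=\delta_R$ for a.e.~$x\in\Om$.
\end{prop}

The rest of this section is devoted to its proof. The set $SO(n)L$ is compact and satisfies \eqref{short}, so we may assume that $L=SO(n)L$. We fix a gradient Young measure $\nu$ on $\Om$ supported in $SO(n)\cup L$, with underlying deformation $y$, and we set
\[
\chi(x):=\nu_x(L),\qquad m(x,r):=\frac1{|B(x,r)|}\int_{B(x,r)}\chi\,dz\quad\mbox{for }B(x,r)\subseteq\Om.
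\]

\subsection{Small volume fractions}

\begin{lemma}\label{density}
There exists $\theta_0=\theta_0(L)\in(0,1)$ such that, if $B(x_0,r)\subseteq\Om$ and $m(x_0,r)\leq\theta_0$, then there exists $R\in SO(n)$ with $\nu_x=\delta_R$ for a.e.~$x\in B(x_0,r/2)$. In particular, $y$ is affine on $B(x_0,r/2)$.
\end{lemma}

\begin{proof}
We first show that there exists $C_0=C_0(L)\geq1$ such that
\begin{equation}\label{decay}
m(x,r/2)\leq C_0\,m(x,r)^{1+\frac1n}\qquad\mbox{whenever }B(x,r)\subseteq\Om.
\end{equation}
By translation and scaling we may suppose that the ball is $B_1:=B(0,1)$, and we choose coordinates in which $\Pi$ is spanned by the first two basis vectors. Let
\[
s:=\frac{2n}{n+1}\in(1,n).
\]
The Sobolev exponent of $s$ is $s^*=2n/(n-1)$, which is also its H\"older conjugate. We apply Theorem \ref{fjm} with exponent $s$ to a sequence generating $\nu$, and we pass to a subsequence along which the rotations converge. This gives $R\in SO(n)$ such that
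\begin{equation}\label{fjmnu}
\int_{B_1}|\na y-R|^s\,dx\leq\int_{B_1}\int|X-R|^s\,d\nu_x(X)\,dx\leq C\int_{B_1}\chi\,dx.
\end{equation}
Here we have used Jensen's inequality, and the fact that $\dist(\cdot,SO(n))$ vanishes on $SO(n)$ and is bounded on $L$.

For $X\in\Mn$, let $\hat X$ be the upper left $2{\times}2$ block of $R^TX$, and define
\[
J(X):=\det(I-\hat X).
\]
This is an affine function of the minors of $X$. The operator norm of $\hat X$ is at most $1$ if $X\in SO(n)$ and, by \eqref{short}, at most $1-\eta$ if $X\in L$. The same bounds hold for the moduli of the eigenvalues $\zeta_1$, $\zeta_2$ of $\hat X$, which are real or complex conjugate. Since $J(X)=(1-\zeta_1)(1-\zeta_2)$, we obtain
\begin{equation}\label{sign}
J\geq0\quad\mbox{on }SO(n),\qquad J\geq\eta^2\quad\mbox{on }L.
\end{equation}
Let $w(x):=x-R^Ty(x)-c$, where $c\in\R^n$ is such that $w$ has mean zero on $B_1$. By \eqref{minors} and \eqref{sign},
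\[
\pa_1w_1\,\pa_2w_2-\pa_2w_1\,\pa_1w_2=J(\na y)\geq\eta^2\chi\qquad\mbox{a.e.~in }B_1.
\]
Fix a nonnegative $\varphi\in C_c^\infty(B_1)$ which equals $1$ on $B(0,1/2)$. An integration by parts, followed by the inequalities of H\"older and of Sobolev--Poincar\'e, gives
\begin{align*}
\eta^2\int_{B(0,1/2)}\chi\,dx
&\leq-\int_{B_1}w_1\,(\pa_1\varphi\,\pa_2w_2-\pa_2\varphi\,\pa_1w_2)\,dx\\
&\leq C\|w\|_{L^{s^*}(B_1)}\|\na w\|_{L^s(B_1)}\leq C\|\na w\|_{L^s(B_1)}^2.
\end{align*}
Since $|\na w|=|\na y-R|$ and $2/s=1+1/n$, estimate \eqref{decay} follows from \eqref{fjmnu}.

We conclude by an iteration in the manner of De Giorgi. Set $\theta_1:=(2C_0)^{-n}$ and $\theta_0:=2^{-n}\theta_1$. By \eqref{decay}, the inequality $m(x,\rho)\leq\theta_1$ implies $m(x,\rho/2)\leq m(x,\rho)/2$. If $m(x_0,r)\leq\theta_0$ and $x\in B(x_0,r/2)$, then $m(x,r/2)\leq\theta_1$, and therefore $m(x,2^{-k}r)\to0$ as $k\to\infty$. By Lebesgue's differentiation theorem, $\chi=0$ a.e.~in $B(x_0,r/2)$. The second inequality in \eqref{fjmnu}, written for this ball, shows that $\nu_x=\delta_R$ a.e.~in it, for some $R\in SO(n)$.
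\end{proof}

\subsection{Continuation of the rigid phase}

We call a two-dimensional subspace $\Pi'$ \emph{admissible} if \eqref{short} holds with $\Pi'$ in place of $\Pi$, for some $\eta'>0$ in place of $\eta$. Since $\na y(x)$ is the barycentre of $\nu_x$, for every unit vector $e\in\Pi'$ we then have
\begin{equation}\label{stretch}
|\na y\,e|\leq1-\eta'\chi\qquad\mbox{a.e.~in }\Om.
\end{equation}

\begin{lemma}\label{slice}
Let $\mathcal B\subseteq\Om$ be an open ball, let $\Pi'$ be admissible, and let $D:=\mathcal B\cap(x_0+\Pi')$ for some $x_0\in\mathcal B$. If $y(x)=x$ on a nonempty relatively open subset of $D$, then $y(x)=x$ for every $x\in D$.
\end{lemma}

\begin{proof}
Consider the relatively closed subset $Z:=\{x\in D:y(x)=x\}$ of $D$. In this proof, its interior and its boundary are taken in the plane $x_0+\Pi'$.

\noindent{\bf Step 1.} \emph{The set $Z$ is convex.} By \eqref{stretch} and by mollification, $y$ is $1$-Lipschitz on $D$. If $a$, $b\in Z$ and $x$ lies on the segment $[a,b]$, then
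\[
|y(x)-a|\leq|x-a|,\qquad|y(x)-b|\leq|x-b|.
\]
The only point of $\R^n$ which satisfies these two bounds is $x$. Hence $x\in Z$.

Suppose now, by contradiction, that $Z\neq D$. Since $D$ is connected, the set $\Gamma:=D\cap\pa Z$ is not empty. It is contained in $Z$, and it is a relatively open part of the boundary of a planar convex set with nonempty interior.

\noindent{\bf Step 2.} \emph{We have}
\begin{equation}\label{lower}
m(z,r)>\theta_0\qquad\mbox{whenever }z\in\Gamma\mbox{ and }B(z,r)\subseteq\mathcal B.
\end{equation}
Otherwise $y$ is affine on $B(z,r/2)$, by Lemma \ref{density}. As $Z$ is convex and has interior points, $Z\cap B(z,r/2)$ has interior points too. So $y$ is the identity on the whole disc $D\cap B(z,r/2)$, which is impossible because $z\in\pa Z$.

\noindent{\bf Step 3.} \emph{Let $a\neq b$ be points of $Z$, and let $T\subset\R^n$ be the right circular cylinder with axis $[a,b]$ and radius $\rho$. If $\overline T\subset\mathcal B$, then}
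\begin{equation}\label{upper}
\int_T\chi\,dx\leq C_1\rho^n,
\end{equation}
\emph{where $C_1$ depends only on $L$ and $\eta'$.} Indeed, let $e:=(b-a)/|b-a|\in\Pi'$ and $g(x):=(x-y(x))\cdot e$. By \eqref{stretch},
\[
\pa_eg=1-e\cdot\na y\,e\geq\eta'\chi\qquad\mbox{a.e.~in }\Om.
\]
The function $g$ vanishes at $a$ and $b$, and its Lipschitz constant on $\mathcal B$ is bounded in terms of $L$. Thus $|g|\leq C\rho$ on the two bases of $T$. Integrating $\pa_eg$ over $T$ gives \eqref{upper}.

\noindent{\bf Step 4.} A convex curve has a tangent at all but countably many points. Hence there is an arc length parametrization $\tau\mapsto z(\tau)$ of a piece of $\Gamma$ such that
\[
z(\tau)=z(0)+\tau e+o(\tau)\qquad\mbox{as }\tau\to0,
\]
with $|e|=1$. Fix a positive integer $k$ and, for small $r>0$, set $z_i:=z(4ir)$ for $i=0,\dots,k+1$. Let $T$ be the cylinder with axis $[z_0,z_{k+1}]$ and radius $2r$. We have $(z_i-z_0)/r\to4ie$ as $r\to0$. Therefore, if $r$ is small enough, the balls $B(z_1,r),\dots,B(z_k,r)$ are pairwise disjoint and contained in $T$, and $\overline T\subset\mathcal B$. From \eqref{lower} and \eqref{upper} we get
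\[
k\,\theta_0\,|B(0,1)|\,r^n\leq\int_T\chi\,dx\leq C_1(2r)^n.
\]
This is a contradiction if $k$ has been chosen large enough.
\end{proof}

We can now prove the proposition.

\begin{proof}[Proof of Proposition \ref{gap}]
Fix a ball $B(x_0,r)\subseteq\Om$ and set $\theta:=\theta_0|B(x_0,r)|/|\Om|$. If $\int_\Om\chi\,dx\leq\theta|\Om|$, then $m(x_0,r)\leq\theta_0$, and by Lemma \ref{density} the map $y$ coincides with a rigid motion on $B(x_0,r/2)$. Since $L=SO(n)L$, we may compose the generating sequence with the inverse of this motion, and so assume that
\[
G:=\mbox{interior of }\{x\in\Om:y(x)=x\}
\]
is not empty.

Let $\mathcal B\subseteq\Om$ be an open ball and let $\Pi'$ be admissible. We claim that
\begin{equation}\label{prop}
x\in G\cap\mathcal B,\quad x'\in\mathcal B,\quad x'-x\in\Pi'\qquad\Longrightarrow\qquad x'\in G.
\end{equation}
Indeed, for every sufficiently small $h\in\R^n$ we have $x+h\in G\cap\mathcal B$ and $x'+h\in\mathcal B$. Lemma \ref{slice}, applied to the plane $x+h+\Pi'$, gives $y(x'+h)=x'+h$.

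Since $L$ is compact, $Q\Pi$ is admissible for every rotation $Q$ close to the identity. So there is a basis $f_1,\dots,f_n$ of $\R^n$ each vector of which belongs to an admissible subspace. Let $x'\in\overline G\cap\Om$ and let $\mathcal B\subseteq\Om$ be a ball centred at $x'$. If $x\in G$ is close enough to $x'$, it can be joined to $x'$ within $\mathcal B$ by a polygonal path with sides parallel to $f_1,\dots,f_n$. By \eqref{prop}, $x'\in G$. Thus $G$ is open and closed in $\Om$, and $G=\Om$.

We have shown that $\na y=I$ in $\Om$. By \eqref{stretch}, $\chi=0$ a.e. Hence $\nu_x$ is supported in $SO(n)$ and has barycentre $I$, so that $\int|X-I|^2d\nu_x(X)=n-2n+n=0$ for a.e.~$x\in\Om$.
\end{proof}

\section{Convex integration applied to incompatible wells}\label{many}

From now until the end of this section $n=3$, and $\Om$ is a bounded Lipschitz domain. We write $\Sigma:=\{X\in\Mt:\det X=1\}$, and $\lambda_1(X)\leq\lambda_2(X)\leq\lambda_3(X)$ are the singular values of $X$. We fix
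\[
H:=\diag(h_1,h_2,h_3),\qquad0<h_1<h_2<h_3,\qquad h_1h_2h_3=1.
\]
By \cite[Theorem 3.2]{ADD}, the inclusion $\na y\in SO(3)\,H\,SO(3)$ can be solved for volume preserving affine boundary data whose singular values lie strictly between $h_1$ and $h_3$. The set $SO(3)\,H\,SO(3)$ is a continuum of wells, with many rank-one connections. We show that finitely many of them suffice, and that all the connections can be avoided.

\begin{theorem}\label{attain}
Let $h_1<\alpha<1<\beta<h_3$. There exist $Q_1,\dots,Q_N\in SO(3)$ such that the wells $SO(3)HQ_j$ are pairwise incompatible, and their union $K$ has the following property. For every $F\in\Sigma$ with $\lambda_1(F)>\alpha$ and $\lambda_3(F)<\beta$ there exists a Lipschitz map $y:\Om\to\R^3$ such that
\begin{equation}\label{dirichlet}
\na y\in K\quad\mbox{a.e.~in }\Om,\qquad y(x)=Fx\quad\mbox{on }\pa\Om.
\end{equation}
\end{theorem}

These solutions are not affine, because $F\notin K$. Since $K$ has no rank-one connections, we need the version of convex integration which is based on the rank-one convex hull. For a compact set $Z\subset\Mt$, the hull $Z^{rc}$ is the set of all $X$ such that $f(X)\leq0$ for every rank-one convex function $f:\Mt\to\R$ which is nonpositive on $Z$. For a relatively open set $U\subset\Sigma$, the hull $U^{rc}$ is the union of the hulls of the compact subsets of $U$.

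\begin{defi}\label{inapp}
A sequence $\{U_i\}_{i\geq1}$ of relatively open subsets of $\Sigma$ is an {\rm in-approximation} of a compact set $K\subset\Sigma$ if the sets $U_i$ are uniformly bounded, $U_i\subseteq U_{i+1}^{rc}$ for every $i$, and $\sup_{X\in U_i}\dist(X,K)\to0$ as $i\to\infty$.
\end{defi}

We use two known results. The first is due to M\"uller and \v Sver\'ak \cite{MS}. The second is due to DeSimone and Dolzmann \cite{DD}, see also \cite[Theorem 3.5]{ADD}.

\begin{theorem}\label{ms}
If $\{U_i\}$ is an in-approximation of a compact set $K\subset\Sigma$ and $F\in U_1$, then problem \eqref{dirichlet} has a Lipschitz solution.
\end{theorem}

\begin{theorem}\label{dd}
Let $H'\in\Sigma$. The lamination convex hull of $SO(3)\,H'\,SO(3)$, that is, the set obtained from it by repeatedly adding rank-one segments, is
\[
\{X\in\Sigma:\lambda_1(X)\geq\lambda_1(H'),\ \lambda_3(X)\leq\lambda_3(H')\}.
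\]
\end{theorem}

As in \cite{ADD}, we move the extreme singular values of $H$ slightly inwards and obtain a matrix $H'$. We then cover $SO(3)\,H'\,SO(3)$ by curved cubes whose coordinate lines are rank-one lines. One vertex of each cube lies on a well, and all the others lie in the hull described by Theorem \ref{dd}. The device of hiding the unwanted extreme points inside the hull comes from the constructions of Kirchheim and Preiss \cite{Kir1,Kir2}.

\begin{proof}[Proof of Theorem \ref{attain}]
{\bf Step 1.} \emph{The cubes.} Let $e_1,e_2,e_3$ be the canonical basis of $\R^3$. The matrix $S_0:=(e_1+e_3)\otimes(e_1-e_3)$ has rank one and null trace, and its symmetric part is $\diag(1,0,-1)$. The matrices $Q\diag(1,0,-1)Q^T$, $Q\in SO(3)$, span the five-dimensional space of symmetric matrices with null trace. By analyticity, this remains true if $Q$ is restricted to a neighbourhood of the identity. We can therefore choose rank-one matrices $S_1,\dots,S_5$ with null trace, whose symmetric parts are linearly independent, and such that
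\begin{equation}\label{inward}
(S_k)_{11}>0>(S_k)_{33},\qquad k=1,\dots,5.
\end{equation}
For $t\in\R^5$ define
\[
\Phi(t):=(I+t_1S_1)\cdots(I+t_5S_5)H\in\Sigma.
\]
In each variable $t_k$ separately, $\Phi$ is affine and its derivative has rank one.

The differential of $(R,t)\mapsto R\Phi(t)$ at $(I,0)\in SO(3)\times\R^5$ sends a skew symmetric matrix $Y$ and a vector $\tau$ to $(Y+\sum_k\tau_kS_k)H$. It is an isomorphism onto the tangent space of $\Sigma$ at $H$. Hence, for $\rho>0$ small, this map is a local diffeomorphism at every point of $SO(3)\times[0,\rho]^5$. In particular, the set
\[
\mathcal C(T):=\{R\Phi(t):R\in SO(3),\ t\in T\}
\]
is open in $\Sigma$ whenever $T\subseteq(0,\rho)^5$ is open.

The singular values of $H$ are simple, so that
\[
\lambda_i(\Phi(t))=h_i\Big(1+\sum_{k=1}^5t_k(S_k)_{ii}\Big)+O(|t|^2).
\]
By \eqref{inward}, after reducing $\rho$, there are constants $0<c<C$ such that
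\begin{equation}\label{sv}
c\sum_{k=1}^5t_k\leq\lambda_1(\Phi(t))-h_1\leq C\sum_{k=1}^5t_k,\qquad
c\sum_{k=1}^5t_k\leq h_3-\lambda_3(\Phi(t))\leq C\sum_{k=1}^5t_k
\end{equation}
for every $t\in[0,\rho]^5$. Choose $\sigma>0$ with $5C\sigma<\min\{c\rho,\alpha-h_1,h_3-\beta\}$, and note that $\sigma<\rho$. Set
\[
H':=\Phi(\sigma,\dots,\sigma),\qquad K':=SO(3)\,H'\,SO(3),
\]
and let $M$ be the lamination convex hull of $K'$. Theorem \ref{dd} and \eqref{sv} give
\begin{equation}\label{U1}
U_1:=\{X\in\Sigma:\lambda_1(X)>\alpha,\ \lambda_3(X)<\beta\}\subseteq M
\end{equation}
and
\begin{equation}\label{vertices}
R\Phi(t)Q\in M\qquad\mbox{if }R,Q\in SO(3),\quad t\in[0,\rho]^5,\quad\max_kt_k=\rho.
\end{equation}

\noindent{\bf Step 2.} \emph{The wells.} The set $V:=\mathcal C((\sigma/2,\rho)^5)$ is a neighbourhood of $H'$ in $\Sigma$, and it is invariant under left multiplication by rotations. Choose $\delta>0$ such that $H'Q\in V$ for every rotation $Q$ with $|Q-I|<2\delta$. If every rotation has distance less than $2\delta$ from one of $Q_1,\dots,Q_N\in SO(3)$, then
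\begin{equation}\label{cover}
K'\subseteq\bigcup_{j=1}^NVQ_j.
\end{equation}
We start from a finite $\delta$-net of $SO(3)$, so that \eqref{cover} survives if each $Q_j$ is moved by less than $\delta$. For $i\neq j$, the function
\[
(Q_1,\dots,Q_N)\mapsto\det(Q_i^TH^2Q_i-Q_j^TH^2Q_j)
\]
is analytic on the connected manifold $SO(3)^N$. It does not vanish when $Q_i=I$ and $Q_j$ permutes the axes cyclically, because $h_1$, $h_2$, $h_3$ are distinct. Its zero set is therefore nowhere dense, and we can fix $Q_1,\dots,Q_N$ so that \eqref{cover} holds and all these determinants are different from zero.

If $\rank(X-Y)\leq1$, then $X^TX-Y^TY=X^T(X-Y)+(X-Y)^TY$ has rank at most two. Hence the wells $SO(3)HQ_j$ are pairwise incompatible.

\noindent{\bf Step 3.} \emph{The in-approximation.} Let $r_i:=2^{-i}\sigma$, let $U_1$ be as in \eqref{U1}, and define
\[
U_i:=\bigcup_{j=1}^N\mathcal C\big((r_i,r_{i-1})^5\big)Q_j,\qquad i\geq2.
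\]
These sets are open in $\Sigma$ and uniformly bounded. Moreover, $\sup_{X\in U_i}\dist(X,K)\to0$, because $\Phi(0)=H$. In view of Theorem \ref{ms}, it remains to check that $U_i\subseteq U_{i+1}^{rc}$ for every $i\geq1$.

Fix $s\in(r_{i+1},r_i)$, so that $s<\sigma/2$, and consider the compact set
\[
Z:=\bigcup_{j=1}^NSO(3)\,\Phi(s,\dots,s)\,Q_j\subset U_{i+1}.
\]
Let $f:\Mt\to\R$ be rank-one convex, hence continuous, and nonpositive on $Z$. Let $\mu:=\max_{K'}f$. Since $M$ is the lamination convex hull of $K'$, we have $f\leq\mu$ on $M$.

For every $R\in SO(3)$ and every $j$, the function $t\mapsto f(R\Phi(t)Q_j)$ is convex in each variable. On $[s,\rho]^5$ it is therefore bounded above by the multilinear interpolation of its values at the vertices. Its value at $(s,\dots,s)$ is at most $0$ and, by \eqref{vertices}, its value at any other vertex is at most $\mu$. Thus
\begin{equation}\label{interp}
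f(R\Phi(t)Q_j)\leq\Big(1-\prod_{k=1}^5\frac{\rho-t_k}{\rho-s}\Big)\mu\qquad\mbox{for every }t\in[s,\rho]^5.
\end{equation}
By \eqref{cover}, a maximum point of $f$ on $K'$ has the form $R\Phi(t)Q_j$ with $t\in(\sigma/2,\rho)^5$. For this $t$ the product in \eqref{interp} is positive, which forces $\mu\leq0$. Consequently $f\leq0$ on $M$ and, by \eqref{interp} again, on each set $\mathcal C([s,\rho]^5)Q_j$. The first fact gives $U_i\subseteq Z^{rc}$ for $i=1$, and the second one for $i\geq2$.
\end{proof}

\begin{remark}
For $n>3$, the map $(x',x'')\mapsto(y(x'),x'')$, with $x'\in\Om$ and $x''\in\R^{n-3}$, is a non-affine solution of \eqref{exact} for the wells $SO(n)\diag(HQ_j,I)$. These are pairwise incompatible, by the rank argument of Step 2. So exact microstructures on finitely many pairwise incompatible wells exist in every dimension $n\geq3$, whereas they do not exist for $n=2$ \cite{BFJK,Sv2}. Our proof gives no useful bound on $N$.
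\end{remark}

\begin{remark}
In Theorem \ref{general} the plane $\Pi$ cannot be allowed to depend on $X$, even if only finitely many planes occur. Indeed, if $h_2<1$, then every matrix of $SO(3)HQ_j$ strictly shortens the plane spanned by $Q_j^Te_1$ and $Q_j^Te_2$. Take $F=I$ in Theorem \ref{attain}, and extend $y$ by the identity to a large ball. The gradient of this map lies a.e.~in $SO(3)\cup K$, and it belongs to each of $SO(3)$ and $K$ on a set of positive measure. Hence \eqref{sep} fails when $L$ is the union of these wells.
\end{remark}

\section{Appendix}\label{app}

Here we deduce Theorem \ref{general} from Proposition \ref{gap}. The method is that of the transition layer estimates in \cite{BJ15,DS}: one of the two phases is covered by sets in which the volume fraction has a prescribed value, and each of these sets carries a definite amount of energy. We give the details because in our case only a small prescribed value is available.

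We use the following truncation result \cite[Proposition A.1]{FJM}.

\begin{lemma}\label{trunc}
Let $\Om\subset\R^n$ be a bounded Lipschitz domain and let $1\leq p<\infty$. There exists $C=C(\Om,p)$ such that for every $y\in W^{1,p}(\Om;\R^n)$ and every $\lambda>0$ there exists $v\in W^{1,\infty}(\Om;\R^n)$ with
\[
\|\na v\|_\infty\leq C\lambda,\qquad|\{v\neq y\}|\leq\frac C{\lambda^p}\int_{\{|\na y|>\lambda\}}|\na y|^p\,dx.
\]
\end{lemma}

Let $\Om$, $L$, $K$, and $p$ be as in Theorem \ref{general}, and let $\theta$ be given by Proposition \ref{gap}. By \eqref{short}, the distance between $L$ and $SO(n)$ is at least $\eta$. For a Sobolev map $y$ we set
\[
E(y):=\{x:\dist(\na y(x),SO(n))>\eta/2\}.
\]

\begin{lemma}\label{cell}
There exists $c=c(L,\Om,p)>0$ with the following property. If $\omega=a+t\Om$ for some $a\in\R^n$ and $t>0$, and if $y\in W^{1,p}(\omega;\R^n)$ satisfies $|E(y)\cap\omega|=\theta|\omega|$, then
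\[
\int_\omega\dist^p(\na y,K)\,dx\geq c|\omega|.
\]
\end{lemma}

\begin{proof}
By translation and scaling it is enough to consider $\omega=\Om$. If the statement is false, there is a sequence $\{y_k\}$ with $|E(y_k)|=\theta|\Om|$ and $\dist(\na y_k,K)\to0$ in $L^p(\Om)$. Let $\lambda:=2\max_{X\in K}|X|$, so that $|X|\leq2\dist(X,K)$ whenever $|X|>\lambda$. Lemma \ref{trunc} gives equi-Lipschitz maps $v_k$ such that $|\{\na v_k\neq\na y_k\}|\to0$. After adding constants to $v_k$ and passing to a subsequence, $\{\na v_k\}$ generates a gradient Young measure $\nu$, which is supported in $K$.

The characteristic function of $\{X:\dist(X,SO(n))>\eta/2\}$ equals $0$ near $SO(n)$ and $1$ near $L$. Therefore
\[
\int_\Om\nu_x(L)\,dx=\lim_{k\to\infty}|E(v_k)|=\lim_{k\to\infty}|E(y_k)|=\theta|\Om|>0.
\]
On the other hand, Proposition \ref{gap} applies to $\nu$ and gives $\nu_x(L)=0$ for a.e.~$x\in\Om$, a contradiction.
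\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
Fix $y\in W^{1,p}(\Om;\R^n)$ and write $E:=E(y)$. Set $P:=E$ if $|E|\leq\theta|\Om|$, and $P:=\Om\setminus E$ otherwise. We claim that
\begin{equation}\label{volume}
|P|\leq C\int_\Om\dist^p(\na y,K)\,dx.
\end{equation}

Let $x\in\Om$ be a point of density one for $P$. For $0<t\leq1$, the set $\omega_{x,t}:=x+t(\Om-x)$ contains $x$, and it is contained in $\Om$ by convexity. The function
\[
t\mapsto\frac{|E\cap\omega_{x,t}|}{|\omega_{x,t}|}
\]
is continuous. If $P=E$, it tends to $1$ as $t\to0$ and is at most $\theta$ at $t=1$. If $P=\Om\setminus E$, it tends to $0$ as $t\to0$ and exceeds $\theta$ at $t=1$. In both cases it takes the value $\theta$ at some $t(x)\in(0,1]$.

By the elementary Vitali covering lemma, the family $\{\omega_{x,t(x)}\}$ has a countable disjoint subfamily $\{\omega_i\}$ such that each member of the family meets some $\omega_i$ having at least half its diameter. Hence almost all of $P$ is covered by balls of radius $3\diam\omega_i$, one for each $i$. Since the sets $\omega_i$ are homothetic to $\Om$, Lemma \ref{cell} gives
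\[
|P|\leq C\sum_i|\omega_i|\leq\frac Cc\sum_i\int_{\omega_i}\dist^p(\na y,K)\,dx,
\]
and \eqref{volume} follows.

Finally, write $d:=\dist(\na y,K)$ and $\ell:=\diam K$. Both $\dist(\na y,SO(n))$ and $\dist(\na y,L)$ are at most $d+\ell$. On $\Om\setminus E$ we have $\dist(\na y,SO(n))=d$. On $E$ we have either $\dist(\na y,L)=d$ or $d>\eta/2$, so that $\dist(\na y,L)\leq(1+2\ell/\eta)d$. Consequently,
\begin{align*}
\int_\Om\dist^p(\na y,SO(n))\,dx&\leq C\int_\Om d^p\,dx+C|E|,\\
\int_\Om\dist^p(\na y,L)\,dx&\leq C\int_\Om d^p\,dx+C|\Om\setminus E|.
\end{align*}
Together with \eqref{volume}, these inequalities prove \eqref{sep}.
\end{proof}

\end{document}
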